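\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\zb}{{\bar z}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\np}{\operatorname{n}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The second variation of $2$-tori in the $n$-sphere}
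\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Urbano's theorem for tori in every codimension: a minimal torus in the round $n$-sphere has Morse index at least $n+2$, and only the Clifford torus attains this value. The proof rests on a comparison, valid in all genera, between the low eigenvalues of the Jacobi operator and those of the Laplacian. The same method applies to the Willmore functional. It shows that the Clifford torus is the only Willmore torus in $S^3$ which is stable in $S^4$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A theorem of Urbano \cite{Urbano} singles out the Clifford torus by its second variation. Among closed orientable minimal surfaces in $S^3$ other than great spheres, it is the only one of Morse index at most $5$. This is the classification step in the proof of the Willmore conjecture by Marques and Neves \cite{MN}, and it is natural to ask for its counterpart in higher codimension. For $2$-spheres, Ball and Madnick \cite{BM} recently found the least possible index and the surfaces that attain it. Their method requires total isotropy, which is automatic in genus zero but exceptional in genus one.

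In this article we treat all minimal tori, in spheres of all dimensions. Two examples play a special role. The \emph{Clifford torus} in $S^3$ and the \emph{equilateral torus} in $S^5$ are the embeddings of $\R^2/(2\pi\mathbb Z)^2$ given by
\[
\tfrac{1}{\sqrt2}\,(e^{is},e^{it}),\qquad \tfrac1{\sqrt3}\,(e^{is},e^{it},e^{-i(s+t)}).
\]
We regard them as surfaces in any larger sphere. Two maps are \emph{congruent} if they differ by a reparametrization and an ambient isometry. Every branched minimal immersion $f$ into a sphere carries a holomorphic \emph{quartic differential} $\langle f_{zz},f_{zz}\rangle\,dz^4$, which vanishes exactly when the curvature ellipses are circles.

\begin{theorem}\label{thm:main}
Let $f:\Sigma\to S^n$ be a branched minimal immersion of a $2$-torus whose image is not a great $2$-sphere. Then
\[
\Ind(f)\ge n+2,
\]
with equality if and only if $f$ is congruent to the Clifford torus. If the quartic differential of $f$ vanishes, then
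\[
\Ind(f)\ge n+3,
\]
with equality if and only if $f$ is congruent to the equilateral torus.
\end{theorem}

Theorem \ref{thm:main} follows from a relation between the extrinsic and intrinsic spectra of a minimal surface. Counting with multiplicity, let
\begin{align*}
N(f)&=\text{the number of eigenvalues $\le 2$ of the Laplacian of the induced metric},\\
N^\perp(f)&=\text{the number of eigenvalues $\le -2$ of the Jacobi operator},
\end{align*}
so that $\Ind(f)\ge N^\perp(f)$. Let $b$ be the total branching order of $f$. Let $h$ be the dimension of the space of holomorphic sections $Z$ of the complexified normal bundle with $\langle Z,f_{zz}\rangle=0$.

\begin{theorem}\label{thm:compare}
Let $f:\Sigma\to S^n$ be a branched minimal immersion of a compact Riemann surface of genus $g$ whose image is not a great $2$-sphere. Then
\[
N(f)-(n-3)(g-1)-b\ \le\ N^\perp(f)\ \le\ N(f)+4(g-1)-b+h .
\]
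In particular, an immersed minimal torus satisfies $N(f)\le N^\perp(f)\le N(f)+h$, and $N^\perp(f)=N(f)$ when $n=3$.
\end{theorem}

Our third result concerns the Willmore functional $\W(f)=\int_\Sigma(1+|H|^2)\,dA$. Its critical tori in $S^3$ form a far larger class than the minimal ones, and each remains critical when $S^3$ is included in $S^4$. We show that one extra dimension destabilizes all of them but one. No embeddedness or energy bound is assumed.

\begin{theorem}\label{thm:willmore}
A Willmore immersion $f$ of a $2$-torus into $S^3$ is stable for $\W$ in $S^4$ if and only if it is congruent to the Clifford torus after a M\"obius transformation. Moreover, there is an absolute constant $c>0$ such that the Willmore index in $S^4$ of every such $f$ is at least $c\,\W(f)-1$.
\end{theorem}

The idea behind Theorems \ref{thm:main} and \ref{thm:compare} is as follows. The trivial bundle $\Sigma\times\C^{n+1}$ is the sum of the position line, the two isotropic tangent lines and the normal bundle, and $\partial/\partial z$ shifts these four summands cyclically. Each summand carries a quadratic form. The form on the position line belongs to the Laplacian shifted by $2$, and the form on the normal bundle belongs to the Jacobi operator shifted by $2$. Consecutive forms satisfy the difference-of-squares identity of \cite{BM}, so non-positive subspaces can be carried from one to the next, at the price of the index of a Cauchy--Riemann operator. On an immersed torus this price is zero. A torus of index $n+2$ is therefore immersed by first eigenfunctions, and such tori are known. For Theorem \ref{thm:willmore} we prove a similar identity, which links the fourth-order Hessian of $\W$ to a scalar Schr\"odinger operator.

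\subsection{Context}

Simons \cite{Simons} showed that the normal parts of constant vectors are eigenfields of the Jacobi operator with eigenvalue $-2$. For a linearly full surface that is not totally geodesic, they give $\Ind(f)\ge n+1$; see El Soufi \cite{ElSoufi}. Ejiri \cite{Ejiri}, Montiel--Urbano \cite{MU}, Karpukhin \cite{Karpukhin} and Ball--Madnick \cite{BM0,BM} obtained much more for totally isotropic surfaces. Karpukhin's work in particular compares the Morse index of a minimal $2$-sphere with the number of Laplace eigenvalues below $2$.

The closest earlier work is that of Kusner and Wang \cite{KW}. They proved the first statement of Theorem \ref{thm:main} for immersed tori in $S^4$. They also proved the bound $n+3$ for immersed tori with vanishing quartic differential, and showed that the equilateral torus attains it. The bound $n+2$ can be obtained from their test sections as well. The substance of Theorem \ref{thm:main} is thus in the two equality statements, which to our knowledge were open for $n\ge5$. For hypersurfaces, Chen and Wang \cite{CW} showed by another comparison argument that a small first Laplace eigenvalue forces a larger index.

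The identity \eqref{eq:identity}, and its use to transfer subspaces, are due to Ball and Madnick \cite[\S5]{BM}, who were inspired by \cite{MU}. They work with a finite sequence of bundles built from the twistor lift. We apply the identity to a cyclic sequence that every minimal surface possesses, and that is familiar from the theory of harmonic tori \cite{Burstall}.

For minimal tori, the first statement of Theorem \ref{thm:willmore} follows from Weiner's second variation formula \cite{Weiner} and a theorem of Montiel and Ros \cite{MR}. For general Willmore tori we know of no earlier result of this kind. The operator $L$ of \S\ref{sect:willmore} is the conformally invariant Hill operator of Burstall--Pedit--Pinkall \cite{BPP}, written in Euclidean terms. The balancing argument that concludes the proof is that of Hersch \cite{Hersch}, Li--Yau \cite{LY} and Urbano \cite{Urbano}. Test functions of logarithmic growth on inverted minimal surfaces were used by Hirsch and M\"ader-Baumdicker \cite{HMB}.

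We do not extend Urbano's theorem to genus $g\ge2$ in higher codimension, where the lower bound of Theorem \ref{thm:compare} deteriorates with $n$. Nor do our results settle the Willmore conjecture in higher codimension.

\subsection{Organization}

In \S\ref{sect:minimal} we set up the cyclic structure equations and recall what we need about total isotropy. In \S\ref{sect:second} we introduce the four quadratic forms and the identity relating them. Theorem \ref{thm:compare} is proved in \S\ref{sect:bounds}, and Theorem \ref{thm:main} in \S\ref{sect:genusone}. Finally, \S\ref{sect:willmore} contains the proof of Theorem \ref{thm:willmore}.

\section{Minimal surfaces in $S^n$}\label{sect:minimal}

\subsection{The structure equations}

Let $\Sigma$ be a compact connected Riemann surface of genus $g$, and let $f:\Sigma\to S^n\subset\R^{n+1}$ be a branched conformal minimal immersion. We write $\langle\cdot,\cdot\rangle$ for the complex bilinear extension of the Euclidean inner product, and $|\cdot|$ for the Hermitian norm. In a holomorphic coordinate $z=x+iy$,
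\begin{equation}\label{eq:minimal}
\langle f_z,f_z\rangle=0,\qquad f_{z\zb}=-|f_z|^2f,\qquad dA=2|f_z|^2\,dx\,dy .
\end{equation}

The line spanned by $f_z$ extends across the branch points to a smooth line subbundle $\T$ of $\Sigma\times\C^{n+1}$. The form $f_z\,dz$ is a holomorphic $\T$-valued $1$-form with $b$ zeros, counted with multiplicity. Let $\N$ be the orthogonal complement of $\C f\oplus\T\oplus\overline\T$. It is the complexification of the real normal bundle, so
\begin{equation}\label{eq:degrees}
\deg\T=2-2g+b,\qquad \deg\N=0,\qquad \operatorname{rank}\N=n-2 .
\end{equation}
With indices read modulo $4$, put
\[
\E_0=\C f,\qquad \E_1=\T,\qquad \E_2=\N,\qquad \E_3=\overline\T .
\]
Let $D$ be the unitary connection on each $\E_j$ obtained by orthogonal projection.

\begin{prop}\label{prop:structure}
There are bundle maps $\Phi:\E_j\to\E_{j+1}$, with $\Phi\,dz$ independent of the coordinate, such that
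\[
\partial_z=D_z+\Phi,\qquad \partial_\zb=D_\zb-\Phi^\dagger ,
\]
where $\Phi^\dagger$ is the pointwise adjoint. They satisfy
\begin{equation}\label{eq:flat}
D_\zb\Phi=\Phi D_\zb,\qquad D_zD_\zb-D_\zb D_z=\Phi\Phi^\dagger-\Phi^\dagger\Phi .
\end{equation}
\end{prop}

\begin{proof}
We check that $\partial_z$ takes sections of $\E_j$ to sections of $\E_j\oplus\E_{j+1}$. By continuity it suffices to work away from the branch points. The cases $j=0$ and $j=3$ follow from \eqref{eq:minimal}. The case $j=1$ follows from $\langle f_{zz},f\rangle=\langle f_{zz},f_z\rangle=0$. For a section $Z$ of $\N$ we have $\langle Z_z,f\rangle=-\langle Z,f_z\rangle=0$ and $\langle Z_z,f_\zb\rangle=-\langle Z,f_{z\zb}\rangle=0$, which is the case $j=2$.

The formula for $\partial_\zb$ holds because the trivial connection is unitary. Equations \eqref{eq:flat} are the components of $[\partial_z,\partial_\zb]=0$ that map $\E_j$ to $\E_{j+1}$ and to $\E_j$.
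\end{proof}

Let $\Omega=\Phi f_z$ be the normal part of $f_{zz}$. Since $D_\zb f_z=0$, equation \eqref{eq:flat} gives $D_\zb\Omega=0$. Thus $\Omega$ has isolated zeros unless it vanishes identically, which happens exactly when the image of $f$ is a great $2$-sphere. The quartic differential is $\langle\Omega,\Omega\rangle\,dz^4$. For $Z\in\Gamma(\N)$, away from the branch points,
\begin{equation}\label{eq:PhiN}
\Phi Z=-\frac{\langle Z,\Omega\rangle}{|f_z|^2}\,f_\zb,\qquad
\Phi^\dagger Z=\frac{\langle Z,\overline\Omega\rangle}{|f_z|^2}\,f_z .
\end{equation}
The number $h$ of Theorem \ref{thm:compare} is therefore the dimension of
\[
\mathcal H=\{Z\in\Gamma(\N): D_\zb Z=0,\ \Phi Z=0\}.
\]

\subsection{Totally isotropic surfaces}\label{ssect:isotropic}

The map $f$ is \emph{totally isotropic} if $\langle\partial_z^jf,\partial_z^lf\rangle=0$ for all $j,l\ge1$. We use two standard facts.

The first is due to Calabi \cite{Calabi}. Suppose that $f$ is not totally isotropic, and let $r\ge2$ be the least integer with $\langle\partial_z^rf,\partial_z^rf\rangle\not\equiv0$. Then $\langle\partial_z^jf,\partial_z^lf\rangle=0$ for $1\le j+l<2r$, and $\langle\partial_z^rf,\partial_z^rf\rangle\,dz^{2r}$ is a holomorphic differential on $\Sigma$.

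The second concerns a totally isotropic $f$ that is linearly full in $S^n$ with $n\ge3$. In this case $n$ is even, and there is a $D$-parallel orthogonal splitting $\N=\N^+\oplus\overline{\N^+}$ in which $\N^+$ is isotropic and contains $\Omega$. See \cite{Calabi} and \cite[\S3.4]{BM}.

\begin{lemma}\label{lem:branched}
If $g=1$ and $f$ has a branch point, then $f$ is totally isotropic.
\end{lemma}

\begin{proof}
Suppose not, and let $r$ be as above. In the global coordinate of $\Sigma=\C/\Lambda$, the function $\langle\partial_z^rf,\partial_z^rf\rangle$ is a non-zero constant. Differentiating the relations with $j+l=2r-1$ shows that it equals $\pm\langle\partial_z^{2r-1}f,f_z\rangle$. This vanishes at a branch point, a contradiction.
\end{proof}

\section{The second variation}\label{sect:second}

The second variation of area of $f$ in the direction of a normal field $Z$ is
\[
I(Z)=\int_\Sigma|\nabla^\perp Z|^2-|(dZ)^\top|^2-2|Z|^2\,dA ,
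\]
and $\Ind(f)$ is the index of this form; see \cite{Simons}, and \cite{EM} for the branched case.

For a form $q$ we write $\ind(q)$ for its index, and $\np(q)$ for the largest dimension of a subspace on which $q\le0$. For the elliptic forms considered here, $\np(q)$ is the sum of the index and the nullity. Neither number changes when a real form is extended to a Hermitian one. Put
\[
S(u)=\int_\Sigma|\nabla u|^2-2|u|^2\,dA,\qquad \widetilde I(Z)=I(Z)+2\int_\Sigma|Z|^2\,dA .
\]
The numbers in Theorem \ref{thm:compare} are $N(f)=\np(S)$ and $N^\perp(f)=\np(\widetilde I)$, and we take these formulas as their definition when $f$ is branched. Clearly $\Ind(f)\ge N^\perp(f)$.

From now on $\|\cdot\|$ and $(\cdot,\cdot)$ denote the $L^2$ norm and Hermitian product with respect to $dx\,dy$. We apply them only to coefficients of $1$-forms, so they do not depend on the coordinate.

\begin{definition}
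For $W\in\Gamma(\E_j)$, let $q_j(W)=\|D_\zb W\|^2-\|\Phi W\|^2$.
\end{definition}

Integrating by parts and using the second equation of \eqref{eq:flat}, we obtain the alternative expression
\begin{equation}\label{eq:qalt}
q_j(W)=\|D_zW\|^2-\|\Phi^\dagger W\|^2 .
\end{equation}

\begin{prop}\label{prop:q0q2}
We have $4q_0(uf)=S(u)$ and $4q_2(Z)=\widetilde I(Z)$. Consequently $N(f)=\np(q_0)$ and $N^\perp(f)=\np(q_2)$.
\end{prop}

\begin{proof}
First, $q_0(uf)=\int(|u_\zb|^2-|f_z|^2|u|^2)\,dx\,dy=\frac14S(u)$ by \eqref{eq:minimal}. Next, the tangential part of $dZ$ is $\Phi Z\,dz-\Phi^\dagger Z\,d\zb$. Hence
\[
\widetilde I(Z)=2\left(\|D_zZ\|^2+\|D_\zb Z\|^2-\|\Phi Z\|^2-\|\Phi^\dagger Z\|^2\right),
\]
and this is $4q_2(Z)$ by the two expressions for $q_2$.
\end{proof}

The next identity is the analogue for our sequence of \cite[Corollary 5.4]{BM}.

\begin{prop}
For $W\in\Gamma(\E_j)$ and $Z\in\Gamma(\E_{j+1})$,
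\begin{equation}\label{eq:identity}
q_j(W)-q_{j+1}(Z)=\|D_\zb W-\Phi^\dagger Z\|^2-\|D_zZ+\Phi W\|^2 .
\end{equation}
\end{prop}

\begin{proof}
Use the definition for $q_j$ and \eqref{eq:qalt} for $q_{j+1}$. The two sides then differ by twice the real part of $(D_\zb W,\Phi^\dagger Z)+(\Phi W,D_zZ)$. This sum vanishes, because \eqref{eq:flat} gives
\[
(D_\zb W,\Phi^\dagger Z)=(D_\zb(\Phi W),Z)=-(\Phi W,D_zZ).\qedhere
\]
\end{proof}

\section{Index bounds}\label{sect:bounds}

In this section we assume that $\Omega\not\equiv0$, and we prove Theorem \ref{thm:compare}. We use the following elementary count. If $T$ is an elliptic operator and $R$ is a linear map from a finite-dimensional space $U$ to the target of $T$, then
\begin{equation}\label{eq:count}
\dim\{(X,u): TX=Ru\}\ \ge\ \dim U+\operatorname{index}T .
\end{equation}
Indeed, solvability imposes at most $\dim\operatorname{coker}T$ conditions on $u$, and $X$ is then free up to $\ker T$. By Riemann--Roch, on a bundle $\E$ of rank $r$,
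\begin{equation}\label{eq:RR}
\operatorname{index}D_\zb=\deg\E+r(1-g),\qquad \operatorname{index}D_z=-\deg\E+r(1-g).
\end{equation}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
There is a subspace $U_2\subset\Gamma(\N)$ with
\[
\dim U_2\ge N(f)-(n-3)(g-1)-b
\]
such that every $Z\in U_2$ satisfies $q_2(Z)\le0$ and $D_zZ\in\Phi(\Gamma(\T))$.
\end{prop}

\begin{proof}
Let $U_0\subset\Gamma(\E_0)$ be a subspace of dimension $N(f)$ on which $q_0\le0$. For $j=0,1$, define
\[
U_{j+1}=\{Z\in\Gamma(\E_{j+1}): D_zZ+\Phi W=0\text{ for some }W\in U_j\}.
\]
For such a pair $(W,Z)$, identity \eqref{eq:identity} gives $q_{j+1}(Z)\le q_j(W)$. So $q_1\le0$ on $U_1$ and $q_2\le0$ on $U_2$.

The bundles $\E_0$ and $\E_1$ have rank one, and on each of them $\Phi$ has only isolated zeros. Therefore $Z$ determines $W$. By \eqref{eq:count}, \eqref{eq:RR} and \eqref{eq:degrees},
\[
\dim U_1\ge\dim U_0+(g-1-b),\qquad \dim U_2\ge\dim U_1+(n-2)(1-g).
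\]
Adding the two inequalities completes the proof.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
We have $N^\perp(f)\le N(f)+4(g-1)-b+h$.
\end{prop}

\begin{proof}
Let $j\in\{0,1\}$, and let $U\subset\Gamma(\E_{j+1})$ be a subspace of dimension $\np(q_{j+1})$ on which $q_{j+1}\le0$. Consider the pairs $(W,Z)\in\Gamma(\E_j)\times U$ with $D_\zb W=\Phi^\dagger Z$. By \eqref{eq:identity} they satisfy $q_j(W)\le q_{j+1}(Z)\le0$.

If $W=0$ in such a pair, then $\Phi^\dagger Z=0$. For $j=0$ this forces $Z=0$. For $j=1$, formula \eqref{eq:qalt} and $q_2(Z)\le0$ force $D_zZ=0$, so that $\overline Z\in\mathcal H$. Hence \eqref{eq:count}, \eqref{eq:RR} and \eqref{eq:degrees} give
\[
\np(q_1)\ge\np(q_2)+3(1-g)+b-h,\qquad \np(q_0)\ge\np(q_1)+1-g .
\]
The claim follows by adding these and applying Proposition \ref{prop:q0q2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
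Combine Propositions \ref{prop:lower} and \ref{prop:upper}. When $n=3$ the bundle $\N$ has rank one, so $\langle Z,\Omega\rangle=0$ implies $Z=0$. Thus $h=0$ in that case.
\end{proof}

\section{Consequences in genus one}\label{sect:genusone}

We now take $\Sigma=\C/\Lambda$ with its global coordinate, so that $\Omega$ is a holomorphic section of $\N$. By the two expressions for $q_2$, both $\mathcal H$ and $\overline{\mathcal H}$ lie in the kernel of $q_2$. Their elements may therefore be added to any non-positive subspace.

\begin{prop}\label{prop:torus}
Let $f:\Sigma\to S^m$ be a linearly full branched minimal torus, with $m\ge3$.
\begin{enumerate}
\item[(a)] If $f$ is totally isotropic, then $N^\perp(f)\ge2m+2$.
\item[(b)] Otherwise $f$ is an immersion and $N^\perp(f)\ge N(f)$. If in addition the quartic differential vanishes, then $N^\perp(f)\ge N(f)+1$.
\end{enumerate}
\end{prop}

\begin{proof}
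(a) For a constant vector $a\in\C^{m+1}$, let $a_j$ be its component in $\E_j$, and let $a^+$ be its component in $\N^+$. The $\N$-component of the equation $\partial_\zb a=0$ is $D_\zb a_2=\Phi^\dagger a_3$. Away from the branch points the right side is a multiple of $\overline\Omega$, so it lies in $\overline{\N^+}$. Thus $D_\zb a^+=0$. Also $\Phi a^+=0$ by \eqref{eq:PhiN}, since $\N^+$ is isotropic. So $a^+\in\mathcal H$.

Suppose that $a^+\equiv0$. Then $\langle\bar a,\Omega\rangle=0$. Now $\partial_\zb\Omega=-\Phi^\dagger\Omega$ is a generically non-zero multiple of $f_z$, so $\langle\bar a,f_z\rangle=0$. Differentiating once more gives $\langle\bar a,f\rangle=0$, and $a=0$ by linear fullness. The sections $a^+$ and their conjugates therefore span a subspace of dimension $2m+2$ in the kernel of $q_2$.

(b) By Lemma \ref{lem:branched} we have $b=0$. So the space $U_2$ of Proposition \ref{prop:lower} has dimension at least $N(f)$.

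Suppose that $\langle\Omega,\Omega\rangle=0$. Then $\Omega\in\mathcal H$, and it suffices to show that $\Omega\notin U_2$. If $\Omega\in U_2$, then $D_z\Omega$ is a multiple of $\Omega$. Since $\Phi\Omega=0$, the same is true of $\partial_z\Omega$. On the dense set where $\Omega\ne0$, the isotropic plane bundle spanned by $f_z$ and $\Omega$ is then preserved by $\partial_z$. It contains every $\partial_z^jf$ with $j\ge1$, so $f$ is totally isotropic. This contradicts the hypothesis.
\end{proof}

The last ingredient is the classification of tori immersed by first eigenfunctions. The case of $S^3$ is due to Montiel and Ros \cite{MR}.

\begin{theorem}[El Soufi--Ilias \cite{EI}]\label{thm:EI}
Let $f$ be a minimal immersion of a $2$-torus into a unit sphere. If the first non-zero eigenvalue of the induced Laplacian is $2$, then $f$ is congruent to the Clifford torus or to the equilateral torus.
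\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S^m\subset S^n$ be the smallest great sphere containing the image of $f$, so that $m\ge3$. Let $f_0$ denote $f$ regarded as a map into $S^m$. Put $k=\ind(S)$, and note that $k\ge1$ because $S(1)<0$.

The normal bundle of $f$ is the sum of that of $f_0$ and $n-m$ constant line bundles. The form $I$ splits accordingly, and it equals $S$ on each constant summand. Hence
\begin{equation}\label{eq:split}
\Ind(f)=\Ind(f_0)+(n-m)k\ \ge\ N^\perp(f_0)+(n-m)k .
\end{equation}
If $f$ is totally isotropic, then Proposition \ref{prop:torus}(a) gives $\Ind(f)\ge n+m+2>n+3$, and there is nothing more to prove.

Otherwise $f$ is an immersion. Let $\varepsilon=1$ if the quartic differential vanishes, and $\varepsilon=0$ if it does not. The $m+1$ coordinate functions of $f_0$ are linearly independent and lie in the kernel of $S$, so $N(f_0)\ge k+m+1$. By Proposition \ref{prop:torus}(b) and \eqref{eq:split},
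\begin{equation}\label{eq:final}
\Ind(f)\ \ge\ (n-m+1)k+m+1+\varepsilon\ \ge\ n+2+\varepsilon .
\end{equation}
This proves both inequalities.

If $\Ind(f)=n+2+\varepsilon$, then $k=1$, which says that the first non-zero eigenvalue of the Laplacian is $2$. Theorem \ref{thm:EI} now applies. The Clifford torus has $\varepsilon=0$ and the equilateral torus has $\varepsilon=1$, so in each equality case $f$ is the torus claimed.

Conversely, both tori have $k=1$. The Clifford torus has index $5$ in $S^3$ \cite{Urbano}, and the equilateral torus has index $8$ in $S^5$ \cite{KW}. By \eqref{eq:split}, their indices in $S^n$ are $n+2$ and $n+3$.
\end{proof}

\begin{rmk}
By \eqref{eq:final}, a minimal torus of index $n+3$ other than the equilateral torus would be linearly full and would have exactly two Laplace eigenvalues below $2$. We do not know whether such a torus exists.
\end{rmk}

\section{Willmore tori}\label{sect:willmore}

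\subsection{The second variation in a new direction}

Let $f:\Sigma\to S^3\subset S^4$ be a conformal Willmore immersion of $\Sigma=\C/\Lambda$. Stereographic projection from a point of $S^3\setminus f(\Sigma)$ turns it into an immersion $F:\Sigma\to\R^3\subset\R^4$, and turns $\W$ into $\int|H|^2\,dA$.

Let $\rho\,|dz|^2$ be the metric induced by $F$, with Laplacian $\Delta=4\rho^{-1}\partial_z\partial_\zb$ and curvature $K$. Let $A$ be the scalar second fundamental form, $A^\circ$ its trace-free part, and $H=\frac12\operatorname{tr}A$. Put $\varphi=A(\partial_z,\partial_z)$, so that $|A^\circ|^2=8|\varphi|^2/\rho^2$. The Gauss, Codazzi and Willmore equations are
\begin{equation}\label{eq:GCW}
K=H^2-\frac{4|\varphi|^2}{\rho^2},\qquad \varphi_\zb=\tfrac12\rho H_z,\qquad H_{z\zb}+\frac{2|\varphi|^2}{\rho}H=0 .
\end{equation}
Willmore immersions are real analytic, and a torus is not totally umbilic. So $\varphi\ne0$ on a dense open set. Integrals with no measure indicated are taken with respect to $dx\,dy$.

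\begin{lemma}\label{lem:hessian}
For $u\in C^\infty(\Sigma,\R)$, we have $\W(F,tu)=\W(F)+t^2p(u)+O(t^4)$, where
\[
p(u)=\int_\Sigma\Big(\tfrac14(\Delta u)^2-\tfrac12H^2|\nabla u|^2-H\,A^\circ(\nabla u,\nabla u)\Big)\,dA .
\]
\end{lemma}

\begin{proof}
The metric of $(F,tu)$ is $\rho\,|dz|^2+t^2du^2$. If $\Delta_t$ and $dA_t$ are its Laplacian and area form, then
\[
4\W(F,tu)=\int_\Sigma\big(|\Delta_tF|^2+t^2(\Delta_tu)^2\big)\,dA_t .
\]
The component of $\Delta_tF$ normal to $F$ is $2H-t^2A(\nabla u,\nabla u)+O(t^4)$, and the tangential component is $O(t^2)$. Also $dA_t=(1+\frac12t^2|\nabla u|^2+O(t^4))\,dA$. Collecting the terms in $t^2$ gives the formula.
\end{proof}

The Willmore index of $f$ in $S^4$ is thus at least $\ind(p)$. We extend $p$ to complex functions by $p(u)=p(\re u)+p(\im u)$. Writing $\bar u_z$ for $\partial_z\bar u$, we have
\begin{equation}\label{eq:pcomplex}
\tfrac14p(u)=\int\frac{|u_{z\zb}|^2}{\rho}-\tfrac14H^2\big(|u_z|^2+|u_\zb|^2\big)-2\re\frac{H\bar\varphi\,u_z\bar u_z}{\rho}.
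\end{equation}
Define
\[
Lu=\rho\Big(\frac{u_z}{\rho}\Big)_z+H\varphi u,\qquad
\omega(u)=\frac{\bar\varphi\,u_z-\bar\varphi_z\,u}{\rho}=\frac{\bar\varphi\,u_z}{\rho}-\tfrac12H_\zb u .
\]

\begin{lemma}\label{lem:factor}
For every complex function $u$,
\[
\omega(u)_z=\frac{\bar\varphi\,Lu}{\rho},\qquad p(u)=4\int\frac{|Lu|^2}{\rho}-8\|\omega(u)\|^2 .
\]
\end{lemma}

\begin{proof}
By the Codazzi equation, $\omega(u)_z=\bar\varphi\,(u_z/\rho)_z-\frac12H_{z\zb}u$. The Willmore equation turns this into the first formula.

For the second, we use the following three expansions. The first is Bochner's formula, and the second is an integration by parts combined with the Codazzi equation.
\begin{align*}
\int\rho\,\Big|\Big(\frac{u_z}{\rho}\Big)_z\Big|^2&=\int\frac{|u_{z\zb}|^2}{\rho}-\tfrac12K|u_z|^2,\\
2\re\int\Big(\frac{u_z}{\rho}\Big)_zH\bar\varphi\,\bar u&=-2\re\int\frac{H\bar\varphi\,u_z\bar u_z}{\rho}+\frac{\bar\varphi H_z\,u_z\bar u}{\rho}+\tfrac12HH_\zb\,u_z\bar u,\\
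2|\omega(u)|^2&=\frac{2|\varphi|^2|u_z|^2}{\rho^2}-2\re\frac{\bar\varphi H_z\,u_z\bar u}{\rho}+\tfrac12|H_z|^2|u|^2 .
\end{align*}
Together with the Gauss equation, they give
\[
\int\frac{|Lu|^2}{\rho}-2\|\omega(u)\|^2=\int\Big(\frac{|u_{z\zb}|^2}{\rho}-2\re\frac{H\bar\varphi\,u_z\bar u_z}{\rho}\Big)+R_1+R_2,
\]
where
\[
R_1=-\int\Big(\tfrac12H^2|u_z|^2+\re(HH_\zb\,u_z\bar u)\Big),\qquad
R_2=\int\Big(\frac{H^2|\varphi|^2}{\rho}-\tfrac12|H_z|^2\Big)|u|^2 .
\]
Integration by parts gives $R_1=\frac12\int H^2\re(\bar u\,u_{z\zb})$. By the Willmore equation, the coefficient of $|u|^2$ in $R_2$ is $-\frac14(H^2)_{z\zb}$, so $R_2=-\frac14\int H^2(|u|^2)_{z\zb}$. Hence
\[
R_1+R_2=-\tfrac14\int H^2\big(|u_z|^2+|u_\zb|^2\big),
\]
and comparison with \eqref{eq:pcomplex} finishes the proof.
\end{proof}

We now compare $p$ with the M\"obius invariant second-order form
\[
s(Z)=\int_\Sigma\big(|\nabla Z|^2-|A^\circ|^2|Z|^2\big)\,dA=4\|Z_\zb\|^2-8\int\frac{|\varphi|^2|Z|^2}{\rho}
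\]
on complex functions. The following identity takes the place of \eqref{eq:identity}.

\begin{prop}\label{prop:willmoreidentity}
If $Lu=\varphi Z$, then
\begin{equation}\label{eq:willmoreidentity}
p(u)=\tfrac12s(Z)-8\,\big\|\omega(u)+\tfrac12Z_\zb\big\|^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\mu=\int|\varphi|^2|Z|^2/\rho$. By Lemma \ref{lem:factor}, $p(u)=4\mu-8\|\omega(u)\|^2$ and
\[
\mu=\int\omega(u)_z\,\overline Z=-(\omega(u),Z_\zb).
\]
Therefore $\|\omega(u)+\frac12Z_\zb\|^2=\|\omega(u)\|^2-\mu+\frac14\|Z_\zb\|^2$. Eliminating $\|\omega(u)\|^2$ gives \eqref{eq:willmoreidentity}.
\end{proof}

\subsection{Lower bounds for the Willmore index}

For a complex function $v$, set
\[
\Q[v]=\frac{vv_{z\zb}-v_zv_\zb}{\rho}+\tfrac14H^2v^2 .
\]
Up to a constant factor, $\Q[\varphi]\,dz^4$ is the quartic differential that Bryant \cite{Bryant} associates to a Willmore immersion. It is holomorphic, as one can also verify directly from \eqref{eq:GCW}. So $\Q=\Q[\varphi]$ is a constant, and we distinguish two cases.

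\begin{prop}\label{prop:Qnonzero}
If $\Q\ne0$, then $\ind(p)\ge\ind(s)-1$.
\end{prop}

\begin{proof}
Let $U$ be a complex space of dimension $\ind(s)$ on which $s$ is negative definite, and let $\widetilde U=\{u:Lu\in\varphi U\}$. The operator $L$ differs from $\partial_z^2$ by lower-order terms, so it is elliptic of index zero. Multiplication by $\varphi$ is injective, and hence $\dim\widetilde U\ge\ind(s)$ by \eqref{eq:count}. By \eqref{eq:willmoreidentity} we have $p\le0$ on $\widetilde U$, with equality only on the subspace
\[
\mathcal Z=\{u: Lu=0,\ \omega(u)=0\}.
\]
It remains to show that $\dim\mathcal Z\le1$.

Let $u\in\mathcal Z$ and $v=\bar u$. The equation $\omega(u)=0$ says that $\gamma=v/\varphi$ is holomorphic on the dense open set where $\varphi\ne0$. On that set, $\Q[v]=\gamma^2\Q$. The left side is smooth on all of $\Sigma$ and holomorphic on a dense open set, so it is constant. As $\Q\ne0$, it follows that $v^2=c^2\varphi^2$ for some constant $c$. Now $\varphi$ is real analytic, and so is $v$, because $Lu=0$. Thus $v=\pm c\varphi$ on all of $\Sigma$, and $\mathcal Z\subset\C\bar\varphi$.
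\end{proof}

\begin{prop}\label{prop:Qzero}
If $\Q=0$, then $\W(f)=4\pi\ell$ for an integer $\ell\ge2$, and $\ind(p)\ge\ell-1$.
\end{prop}

\begin{proof}
We use Bryant's classification \cite{Bryant} of compact Willmore surfaces with $\Q=0$ that are not round spheres. After a translation, $F^{-1}(0)=\{z_1,\dots,z_\ell\}$ is non-empty, the inversion $X=F/|F|^2$ is a minimal immersion of $\Sigma\setminus F^{-1}(0)$, and $\W(f)=4\pi\ell$. Since $\W>4\pi$ for a torus, $\ell\ge2$.

Let $u$ be a real function vanishing near the points $z_i$, and put $v=u/|F|^2$. Inversion in $\R^4$ carries $(F,tu)$ to $(X,tv)+O(t^2)$. This variation is compactly supported, so the change in $\int|H|^2\,dA$ is the same before and after inversion. The term $O(t^2)$ does not affect the second variation, because $X$ is critical. The metric of $X$ is $\rho\,|F|^{-4}|dz|^2$, so the computation of Lemma \ref{lem:hessian}, with $H=0$, gives
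\begin{equation}\label{eq:inverted}
p(u)=4\int\frac{|F|^4\,(v_{z\zb})^2}{\rho}.
\end{equation}

For $c\in\R^\ell$ with $\sum c_i=0$, let $G_c$ be the harmonic function on $\Sigma\setminus F^{-1}(0)$ of mean zero such that $G_c-c_i\log|z-z_i|$ is smooth near $z_i$. Then $u_c=|F|^2G_c$ lies in $W^{2,2}(\Sigma)$, the natural domain of $p$. Let $\chi_\delta$ be a standard cut-off that vanishes within distance $\delta$ of the points $z_i$ and equals $1$ beyond distance $2\delta$. Since $|F|$ is comparable to $|z-z_i|$ near $z_i$, we have $\chi_\delta u_c\to u_c$ in $W^{2,2}$ as $\delta\to0$. Moreover, \eqref{eq:inverted} gives $p(\chi_\delta u_c)=O(\delta^2\log^2\delta)$. So $p$ vanishes on the $(\ell-1)$-dimensional space of functions $u_c$.

For $c\ne0$, the function $u_c$ is not of class $C^2$. By elliptic regularity it does not lie in the kernel of $p$. It therefore has a non-zero component in the negative eigenspaces of $p$, since otherwise $p(u_c)=0$ would place it in the kernel. The projection to the negative eigenspaces is thus injective on our space, and $\ind(p)\ge\ell-1$.
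\end{proof}

\subsection{The Clifford torus}

\begin{lemma}\label{lem:hersch}
If $\ind(s)\le1$, then $f$ is congruent to the Clifford torus after a M\"obius transformation.
\end{lemma}

\begin{proof}
Both $s$ and the measure $|A^\circ|^2dA$ are conformally invariant, so we may compute them in $S^3$. We have $s(1)<0$. The functions $s$-orthogonal to the constants are those with $\int Z|A^\circ|^2dA=0$, and by hypothesis $s\ge0$ on this hyperplane.

By Hersch's lemma \cite{Hersch,LY}, after a M\"obius transformation the four coordinates $f_a$ of $f$ lie in the hyperplane. Summing the inequalities $s(f_a)\ge0$ gives
\[
\int_\Sigma|A^\circ|^2\,dA\ \le\ 2\operatorname{Area}(f)\ \le\ 2\W(f)\ =\ \int_\Sigma|A^\circ|^2\,dA ,
\]
where the last equality is the Gauss--Bonnet theorem for a torus. So equality holds throughout. Hence $f$ is minimal, and $s(f_a)=0$ for each $a$.

Each $f_a$ thus minimizes $s$ on the hyperplane and is $s$-orthogonal to the constants. It therefore lies in the kernel of $s$. It also lies in the kernel of $S$, because $f$ is minimal. Comparing the two equations gives $|A^\circ|^2\equiv2$. Then $s=S$, so the first non-zero eigenvalue of the Laplacian is $2$, and Theorem \ref{thm:EI} applies.
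\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:willmore}]
Suppose that $f$ is stable in $S^4$, so that $\ind(p)=0$. Proposition \ref{prop:Qzero} excludes $\Q=0$. Proposition \ref{prop:Qnonzero} then gives $\ind(s)\le1$, and Lemma \ref{lem:hersch} identifies $f$.

Conversely, Weiner \cite{Weiner} showed that the Hessian of $\W$ at a minimal surface in a sphere is a positive multiple of $J(J+2)$, where $J$ is the Jacobi operator of $I$. For the Clifford torus in $S^4$ we have $J=(-\Delta-4)\oplus(-\Delta-2)$, and the spectrum of $-\Delta$ begins with $0,2,4$. So $J$ has no eigenvalue in $(-2,0)$, and the Clifford torus is stable.

For the last statement we use the theorem of Korevaar \cite{Korevaar}, in the form given by Grigor'yan, Netrusov and Yau \cite{GNY}. There is an absolute constant $c_0>0$ such that, for every Riemannian $2$-torus and every smooth $V\ge0$, the operator $-\Delta-V$ has at least $c_0\int V\,dA$ negative eigenvalues. Since $\int|A^\circ|^2dA=2\W(f)$, this gives $\ind(s)\ge2c_0\W(f)$. Propositions \ref{prop:Qnonzero} and \ref{prop:Qzero} now yield $\ind(p)\ge c\,\W(f)-1$ with $c=\min\{2c_0,\frac1{4\pi}\}$.
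\end{proof}

\end{document}
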